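\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{exa}[lemma]{Example}
\newtheorem{rema}[lemma]{Remark}

\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcO}{\mathcal{O}}

\begin{document}

\title[Shioda's conjecture for surfaces in projective $3$-space]
{Shioda's conjecture for surfaces in projective $3$-space: Supersingular hypersurfaces with finitely many rational curves}
\author{Claude}
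\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper shows that Shioda's unirationality conjecture fails for smooth surfaces in $\mathbb{P}^3$, in every positive characteristic. We first write down explicit deformations of the Fermat surface of degree $q+1$, where $q$ is a power of the characteristic, and check that their Picard number equals their second Betti number. We then study curves of genus at most one on these surfaces by descending their tangent lines along the Frobenius morphism. The outcome is that each surface contains exactly $q+1$ rational curves and no curve of geometric genus one. In particular, these surfaces are supersingular and simply connected, but not uniruled. They can be chosen to be defined over the prime field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this paper is the relationship between two properties of an algebraic surface in positive characteristic, {\it unirationality} and {\it supersingularity}. The first implies the second, and the two are equivalent for Fermat surfaces. We prove that the equivalence does not extend to all smooth surfaces in $\mbP^3$, whatever the characteristic.

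\subsection{Review of unirational and supersingular surfaces}

Let $X$ be a smooth projective surface over an algebraically closed field $k$. It is {\it unirational} if there is a dominant rational map $\mbP^2 \dashrightarrow X$, and {\it uniruled} if there is a dominant rational map $T \times \mbP^1 \dashrightarrow X$ for some curve $T$. Unirational surfaces are uniruled.

In characteristic zero, Castelnuovo's criterion shows that a unirational surface is rational. O. Zariski found that this is false in characteristic $p>0$ (cf.~\cite{Za}). T. Shioda later showed that the Fermat surface of degree $q+1$ is unirational whenever $q$ is a power of $p$, although it is of general type for $q \geq 4$ (cf.~\cite{Sh1}). In the same paper he proved that every unirational surface satisfies
\[
\rho (X) = b_2 (X),
\]
where $\rho$ is the Picard number and $b_2$ is the second $\ell$-adic Betti number. A surface with this property is called {\it supersingular} (in the sense of Shioda).

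Supersingularity alone does not imply unirationality. Shioda gave examples among Godeaux surfaces, where the obstruction comes from an \'etale covering (cf.~\cite{Sh2}). In 1977 he proposed the following statement (cf.~\cite{Sh2}, \cite{Sh3}).

\begin{conj}[Shioda]
A simply connected smooth projective surface in positive characteristic is unirational if and only if it is supersingular.
\end{conj}

Every smooth surface in $\mbP^3$ is simply connected. For such a surface, the conjecture therefore predicts that unirationality can be read off from the Picard number.

\subsection{Previous works related to Shioda's conjecture}

The main evidence among surfaces of general type comes from $\mbP^3$. T. Shioda and T. Katsura proved that, for the Fermat surface of degree $d \geq 4$ with $p \nmid d$, the following conditions are equivalent (cf.~\cite{SK}):
\begin{itemize}
\item it is unirational;
\item it is supersingular;
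\item some power of $p$ is congruent to $-1$ modulo $d$.
\end{itemize}
The conjecture also holds for Kummer surfaces in odd characteristic (cf.~\cite{Sh3}) and for K3 surfaces in characteristic $2$ (cf.~\cite{RS}).

In 2025, B. Church disproved the general form of the conjecture (cf.~\cite{Ch}). His counterexample is a product-quotient surface, and his obstruction combines symmetric differentials with the Frobenius morphisms of the two factors. To the best of our knowledge, the case of smooth surfaces in $\mbP^3$ has remained open.

\subsection{Results in this paper}

Our first result settles this case in the negative.

\begin{intthm}[cf. Theorem \ref{Tmain} and Example \ref{Eexp}] \label{TA}
Let $k$ be an algebraically closed field of characteristic $p>0$, and set
\[
(q, n) :=
\begin{cases}
(32, 12) & \text{if $p=2$}, \\
(27, 12) & \text{if $p=3$}, \\
(p^2, 2p) & \text{if $p \geq 5$}.
\end{cases}
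\]
Let $X \subseteq \mbP^3$ be the surface defined by
\[
y^q w - y w^q = x^{q+1} - z^{q+1} + x^n w^{q+1-n}.
\]
Then $X$ has the following properties:
\begin{itemize}
\item[(i)] It is smooth and simply connected, and $\rho (X) = b_2 (X) = q^3-q^2+q+1$.
\item[(ii)] It is not uniruled. In particular, it is not unirational.
\end{itemize}
The same is true when $q$ is replaced by any larger power of $p$.
\end{intthm}

Assertion (ii) comes from a complete list of the rational and elliptic curves on a larger class of surfaces. Let $e \geq p$ and $q$ be powers of $p$, and let $m$ be a positive integer, such that
\begin{equation} \label{Ehyp}
p \nmid m, \qquad (m-1)e \geq 5, \qquad q \geq (m+1)e+7.
\end{equation}
For a polynomial $\psi \in k[T]$ of degree at most $m$, let $X_\psi \subseteq \mbP^3$ be the closure of the affine surface
\begin{equation} \label{Eaff}
y^q - y = x^{q+1} + \psi (x)^e - z^{q+1}.
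\end{equation}

\begin{intthm}[cf. Proposition \ref{Psmooth} and Theorem \ref{Tcurves}] \label{TB}
Suppose that $\deg \psi = m$. Then $X_\psi$ is a smooth surface of degree $q+1$, and its only curves of geometric genus at most $1$ are the $q+1$ lines in the plane at infinity.
\end{intthm}

No genericity is required of $\psi$, so the theorem applies over $\overline{\mbF}_p$. On the other hand, $X_0$ is the Fermat surface of degree $q+1$, written in different coordinates. Thus the counterexamples are deformations of Shioda's unirational surfaces.

\begin{intthm}[cf. Corollary \ref{Cpencil}] \label{TC}
Let $R \in k[T]$ be an additive polynomial of degree $m-1$, and set $\psi := T \cdot R(T)$. Then the surfaces $X_{t\psi}$ $(t \in k)$ form a smooth family, and all of them are supersingular. The member with $t=0$ is unirational, and no other member is uniruled.
\end{intthm}

We indicate the method. Supersingularity follows from the fact that $X_\psi$ is dominated by a product of two Artin-Schreier curves, of the kind studied by G. van der Geer and M. van der Vlugt (cf.~\cite{GV}). This is an additive counterpart of the inductive structure of Fermat varieties in \cite{SK}.

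For Theorem \ref{TB}, consider a curve of genus at most $1$ and of degree $N$ on \eqref{Eaff}. Using the Frobenius morphisms of the two factors, as Church does, we reduce to the case $dx \neq 0$, $dz \neq 0$. The tangent line of the curve is then described by two slopes and two intercepts, each of degree at most $2N$. We show that the slopes are $q$-th powers and that the intercepts are $e$-th powers. After extracting roots, the equation of the surface identifies $\psi'(x)\,dx$ with the differential of a function of degree at most $4N/e$, and $\psi'(x)\,dx$ has too many zeros for this. The estimates are Wronskian estimates in the style of \cite{Ma}. For the general theory of curves with inseparable Gauss map, see \cite{HK} and \cite{SV}.

\begin{rema}[Range of degrees]
Our surfaces have degree $q+1 \geq 26$, and this degree is larger than the characteristic. The argument gives no information on quartic or quintic surfaces, or on a fixed degree in large characteristic.
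\end{rema}

\subsection{Notation and Conventions}

The letter $k$ always denotes an algebraically closed field of characteristic $p>0$. Curves and surfaces are integral and defined over $k$, unless another field is named. The homogeneous coordinates of $\mbP^3$ are $[x:y:z:w]$, and the {\it plane at infinity} is $\{ w = 0\}$. A polynomial is {\it additive} if it is a linear combination of the monomials $T^{p^i}$ $(i \geq 0)$.

We fix $(q, e, m)$ satisfying \eqref{Ehyp}. Note that $q \geq (m-1)e+2e+7 \geq 16$, that $me \leq q-1$, and that $p$ divides both $e$ and $q/e$. For $\psi \in k[T]$ with $\deg \psi \leq m$, we put
\[
F_\psi (T) := T^{q+1} + \psi (T)^e.
\]
This polynomial has degree $q+1$, and its derivative is $T^q$. If $r$ is a power of $p$, then $\psi_r$ denotes the polynomial obtained from $\psi$ by taking the $r$-th root of each coefficient. Hence
\begin{equation} \label{Eroot}
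F_\psi (T^r) = F_{\psi_r}(T)^r.
\end{equation}

\section{The surfaces $X_\psi$ and their Picard numbers}

This section treats the cohomological half of the argument. We check that $X_\psi$ is smooth, and that it is supersingular when $\psi (T) = T \cdot R(T)$ with $R$ additive (cf. Proposition \ref{Pss}).

\subsection{Smoothness}

Let $\psi$ be a polynomial of degree at most $m$. Denote by $C_\psi \subseteq \mbP^2$ the closure of the affine curve $y^q - y = F_\psi (x)$.

\begin{prop} \label{Psmooth}
\begin{itemize}
\item[(i)] $X_\psi$ is a smooth and simply connected surface of degree $q+1$, with $b_2 (X_\psi) = q^3-q^2+q+1$. It meets the plane at infinity in $q+1$ distinct lines.
\item[(ii)] $C_\psi$ is a smooth curve of genus $q(q-1)/2$, and it has exactly one point at infinity.
\end{itemize}
\end{prop}
\begin{proof}
The surface $X_\psi$ is the zero locus of
\[
y^q w - y w^q - x^{q+1} + z^{q+1} - w^{q+1} \psi (x/w)^e.
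\]
The partial derivative with respect to $y$ is $-w^q$, so a singular point must satisfy $w=0$. The last term is divisible by $w^2$, because $me \leq q-1$. Hence, on $\{w=0\}$, the partial derivatives with respect to $x$, $z$, $w$ are $-x^q$, $z^q$, $y^q$. They have no common zero there, so $X_\psi$ is smooth. Its section at infinity is given by $x^{q+1} = z^{q+1}$.

A smooth surface of degree $d$ in $\mbP^3$ has trivial \'etale fundamental group by the Lefschetz theorem (cf.~\cite[Expos\'e XII]{SGA2}), and its second Betti number is $d^3-4d^2+6d-2$. Taking $d=q+1$, we obtain (i).

The same computation without the variable $z$ shows that $C_\psi$ is a smooth plane curve of degree $q+1$, whose only point at infinity is $x=w=0$. This gives (ii).
\end{proof}

\subsection{Supersingularity}

The next lemma is essentially due to van der Geer and van der Vlugt (cf.~\cite{GV}). We include a proof of the form that we need.

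\begin{lemma} \label{Lss}
Let $\psi (T) = T \cdot R(T)$, where $R$ is an additive polynomial, possibly zero, of degree at most $m-1$. Then the Jacobian of $C_\psi$ is isogenous to a power of a supersingular elliptic curve.
\end{lemma}
\begin{proof}
Over an algebraically closed field, an abelian variety all of whose Newton slopes equal $1/2$ is isogenous to a power of a supersingular elliptic curve (cf.~\cite[Theorem 4.2]{Oo}). As $R$ varies, the curves $C_\psi$ form a smooth proper family over an affine space defined over $\mbF_p$. The locus where all slopes equal $1/2$ is closed (cf.~\cite[Theorem 2.3.1]{Ka}). It therefore suffices to compute the slopes when the coefficients of $R$ lie in a finite field.

Let $\mbF_Q$ be a finite field containing $\mbF_q$ and these coefficients. Put $\chi (b) := \zeta_p^{\mathrm{Tr}(b)}$, where $\mathrm{Tr}$ is the trace from $\mbF_Q$ to $\mbF_p$ and $\zeta_p$ is a primitive complex $p$-th root of unity. For $b \in \mbF_Q$, the equation $y^q-y=b$ has $\sum_{\lambda \in \mbF_q} \chi (\lambda b)$ solutions in $\mbF_Q$. Hence
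\[
\sharp C_\psi (\mbF_Q) = 1 + Q + \sum_{\lambda \in \mbF_q^\times} S_\lambda, \qquad S_\lambda := \sum_{x \in \mbF_Q} \chi (\lambda F_\psi (x)).
\]
Every monomial of $F_\psi$ has the form $T^{p^i+p^j}$, so $B(x, u) := F_\psi (x+u) - F_\psi (x) - F_\psi (u)$ is additive in $x$. In the identity
\[
S_\lambda \overline{S_\lambda} = \sum_{u \in \mbF_Q} \chi (\lambda F_\psi (u)) \sum_{x \in \mbF_Q} \chi (\lambda B(x, u)),
\]
each inner sum is thus $0$ or $Q$, and $Q$ divides $S_\lambda \overline{S_\lambda}$ in $\mbZ [\zeta_p]$. This ring has only one prime above $p$, so $S_\lambda$ and $\overline{S_\lambda}$ have the same valuation at that prime. It follows that $S_\lambda/\sqrt{Q}$ is an algebraic integer.

Write the Frobenius eigenvalues of $C_\psi$ over $\mbF_Q$ as $\theta_i \sqrt{Q}$. Applying the above to all finite extensions of $\mbF_Q$, we find that $\sum_i \theta_i^l$ is an algebraic integer for every $l \geq 1$. The series
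\[
\sum_{l \geq 1} \Big( \sum_i \theta_i^l \Big) T^l = \sum_i \frac{\theta_i T}{1-\theta_i T}
\]
then converges on the open $p$-adic unit disc, and so has no pole there. Hence every $\theta_i$ is $p$-adically integral, i.e., every slope is at least $1/2$. The slopes are symmetric about $1/2$, so all of them equal $1/2$.
\end{proof}

\begin{prop} \label{Pss}
For $\psi$ as in Lemma \ref{Lss}, we have $\rho (X_\psi) = b_2 (X_\psi)$.
\end{prop}
\begin{proof}
Put $g := q(q-1)/2$. All supersingular elliptic curves over $k$ are isogenous, and their endomorphism rings have rank $4$. By Lemma \ref{Lss},
\[
\rho (C_\psi \times C_0) = 2 + \mathrm{rank}\, \mathrm{Hom} (\mathrm{Jac}(C_\psi), \mathrm{Jac}(C_0)) = 2 + 4g^2 = b_2 (C_\psi \times C_0).
\]
The assignment $((x, y_1), (z, y_2)) \mapsto (x, y_1-y_2, z)$ defines a dominant rational map $C_\psi \times C_0 \dashrightarrow X_\psi$. After finitely many blow-ups at points, it becomes a surjective morphism $\pi : Y \rightarrow X_\psi$. Each blow-up increases both $\rho$ and $b_2$ by one, so $H^2 (Y, \mbQ_\ell (1))$ is spanned by divisor classes for a prime $\ell \neq p$.

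Since $\pi_* \pi^*$ is multiplication by $\deg \pi$, the map $\pi_* : H^2 (Y, \mbQ_\ell (1)) \rightarrow H^2 (X_\psi, \mbQ_\ell (1))$ is surjective. It sends divisor classes to divisor classes, and the assertion follows.
\end{proof}

\section{Heights on curves of genus at most one}

Here we collect the elementary estimates used in the next section. In both sections, $\Gamma$ is a smooth projective curve of genus at most $1$, and $K$ is its function field. Thus $\deg \Omega_\Gamma \leq 0$. Recall that an element $f \in K$ satisfies $df=0$ if and only if it is a $p$-th power in $K$.

\subsection{Definition of the height}

Let $(f_0, \cdots, f_l)$ be a nonzero tuple of rational functions, or of rational differentials, on $\Gamma$. It defines a morphism $\Gamma \rightarrow \mbP^l$. The degree of the pull-back of $\mcO (1)$ is called the {\bf height} of the tuple, and is denoted by
\[
h(f_0 : \cdots : f_l).
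\]
For $f \in K$, we abbreviate $h(1:f)$ to $h(f)$. If $f \neq 0$, this is the number of zeros of $f$, and also the number of its poles, counted with multiplicity. The following properties are immediate from the definition, and will be used without comment:
\begin{itemize}
\item If all the $f_i$ are global sections of one line bundle, then the height is at most the degree of that line bundle.
\item Deleting entries does not increase the height, as long as the tuple stays nonzero.
\item Raising all entries of a tuple of functions to the $r$-th power multiplies the height by $r$.
\item $h(1:f_1: \cdots :f_l)$ is the degree of the {\bf polar divisor} of $(f_1, \cdots, f_l)$, i.e., of the smallest effective divisor $E$ such that every $f_i$ is a global section of $\mcO_\Gamma (E)$.
\end{itemize}

\subsection{Wronskian estimates}

The first estimate is the Pl\"ucker bound for the degree of the Gauss map.

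\begin{lemma} \label{Lpl}
Let $f_1, \cdots, f_l \in K$, and let $E$ be their polar divisor. Then the differentials
\[
df_i, \qquad f_i\, df_j - f_j\, df_i \qquad (1 \leq i, j \leq l)
\]
are global sections of $\Omega_\Gamma (2E)$. In particular, every nonzero tuple chosen from them has height at most $2 h(1:f_1: \cdots :f_l)$.
\end{lemma}
\begin{proof}
Put $f_0 := 1$, so that $df_j = f_0\, df_j - f_j\, df_0$. Let $s$ be a local equation of $E$. The functions $g_i := s f_i$ are regular, and
\[
f_i\, df_j - f_j\, df_i = s^{-2} (g_i\, dg_j - g_j\, dg_i) \qquad (0 \leq i, j \leq l).
\]
This proves the first assertion. The second follows because $\deg \Omega_\Gamma (2E) \leq 2 \deg E$.
\end{proof}

\begin{lemma} \label{Lzero}
Let $u, \theta \in K$ with $du \neq 0$, and let $\Phi \in k[T]$ be a nonzero polynomial. If $d\theta = \Phi (u)\, du$, then
\[
\deg \Phi \cdot h(u) \leq 2 h(\theta).
\]
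\end{lemma}
\begin{proof}
The function $\Phi (u)$ has $\deg \Phi \cdot h(u)$ zeros. At each of them $u$ is regular, and so is $du$. The nonzero differential $d\theta$ therefore has at least $\deg \Phi \cdot h(u)$ zeros. By Lemma \ref{Lpl} it has at most $2h(\theta)$ poles, and it has no more zeros than poles because $\deg \Omega_\Gamma \leq 0$.
\end{proof}

\section{Frobenius descent of tangent lines}

The goal of this section is to show that \eqref{Eaff} has only constant solutions in $K$ when $\deg \psi = m$ (cf. Theorem \ref{Tcurves}). We take a nonconstant solution of least height and examine its tangent line.

\subsection{Minimal solutions}

\begin{defi}
A {\bf solution} is a quadruple $(\psi, x, y, z)$, where $\psi \in k[T]$ has degree exactly $m$ and $x, y, z$ are elements of $K$, not all constant, such that
\begin{equation} \label{Esol}
y^q - y = F_\psi (x) - F_0 (z).
\end{equation}
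A solution is {\bf minimal} if $h(x)+h(z)$ is least among all solutions. Here $\psi$ is allowed to vary.
\end{defi}

Given a solution, we write
\[
N := h(1:x:y:z) > 0, \qquad M := h(1:x:z).
\]
Differentiation of \eqref{Esol} gives
\begin{equation} \label{Ediff}
dy = z^q\, dz - x^q\, dx.
\end{equation}

\begin{lemma} \label{Lbasic}
For every solution, both $x$ and $z$ are nonconstant, and
\begin{equation} \label{EMN}
qM > (q-1) N.
\end{equation}
\end{lemma}
\begin{proof}
If $x$ and $z$ were both constant, then $y$ would be constant too. Suppose that exactly one of them is constant. After a translation of $y$ by a constant, and possibly a change of sign, \eqref{Esol} defines a nonconstant morphism from $\Gamma$ to $C_\psi$ or to $C_0$. These curves have genus at least $2$. This is impossible by the Riemann-Hurwitz formula, applied to the separable part of the morphism.

Next, let $a \geq 0$ be the multiplicity of a point in the polar divisor of $(x,z)$. If $y$ has a pole of order $b>0$ at this point, then \eqref{Esol} gives $qb \leq (q+1)a$. Hence $qN \leq (q+1)M$, and so $qM \geq q^2 N/(q+1) > (q-1)N$.
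\end{proof}

The following reduction by partial Frobenius morphisms is the analogue, for our surfaces, of the one used in \cite{Ch}.

\begin{lemma} \label{Lmin}
For a minimal solution, neither $x$ nor $z$ is a $q$-th power in $K$, and at least one of $dx$, $dz$ is nonzero.
\end{lemma}
\begin{proof}
We use \eqref{Eroot}. If $x = u^q$, then $(\psi_q, u, y - F_{\psi_q}(u), z)$ is a solution. If $z = u^q$, then $(\psi, x, y + u^{q+1}, u)$ is a solution. If $dx=dz=0$, then $dy=0$ by \eqref{Ediff}, and $(\psi_p, x^{1/p}, y^{1/p}, z^{1/p})$ is a solution. Since $x$ and $z$ are nonconstant, each of these has a smaller value of $h(x)+h(z)$.
\end{proof}

\begin{prop} \label{Psep}
For a minimal solution, we have $dx \neq 0$ and $dz \neq 0$.
\end{prop}
\begin{proof}
Assume the contrary. By Lemma \ref{Lmin}, one of the two functions $x$, $z$, which we call $v$, satisfies $dv \neq 0$. The other has the form $u^r$, where $du \neq 0$ and $r$ is a power of $p$ with $p \leq r < q$. By \eqref{Eroot}, equation \eqref{Esol} becomes
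\[
y^q - y = F(v) + G(u)^r,
\]
where $F$ and $G$ are polynomials of degree $q+1$ with derivatives $\pm T^q$.

Differentiating, we get $dy = \pm v^q\, dv$. By Lemma \ref{Lpl},
\begin{equation} \label{Ev}
q \cdot h(v) = h(dv:dy) \leq 2N.
\end{equation}
Now put $\theta := y^{q/r} - G(u)$. Then $\theta^r = y + F(v)$, so \eqref{Ev} yields
\[
r \cdot h(\theta) \leq h(y) + (q+1) h(v) \leq N + \frac{2(q+1)}{q} N \leq 4N.
\]
Since $p$ divides $q/r$, we have $d\theta = \pm u^q\, du$. Lemma \ref{Lzero} gives $q \cdot h(u) \leq 2h(\theta)$, and therefore $q \cdot h(u^r) \leq 8N$. Adding \eqref{Ev}, we obtain
\[
qM \leq q \cdot h(v) + q \cdot h(u^r) \leq 10 N.
\]
This contradicts \eqref{EMN}, because $q \geq 16$.
\end{proof}

\subsection{Descent I (Slopes)} \label{SSslope}

In this subsection and the next, $(\psi, x, y, z)$ is a minimal solution. By Proposition \ref{Psep}, we may describe its tangent line by the {\bf slopes} and the {\bf intercepts}
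\[
a := \frac{dy}{dx}, \quad b := \frac{dz}{dx} \neq 0, \qquad \text{and} \qquad \eta := y - ax, \quad \xi := z - bx.
\]
Lemma \ref{Lpl}, applied to $(x,y,z)$, shows that
\begin{equation} \label{Egauss}
h(1:a:b) \leq 2N, \qquad h(1:\xi:\eta) \leq 2N.
\end{equation}
Equation \eqref{Ediff} reads
\begin{equation} \label{Eslope}
a = z^q b - x^q.
\end{equation}

\begin{prop} \label{Pslope}
Both $a$ and $b$ are $q$-th powers in $K$.
\end{prop}
\begin{proof}
If not, then we can write $a = a_1^r$ and $b = b_1^r$, where $r$ is a power of $p$ with $1 \leq r < q$ and $(da_1, db_1) \neq (0,0)$. Put $s := q/r$, which is divisible by $p$. Taking $r$-th roots in \eqref{Eslope} and then differentiating, we get
\[
a_1 = z^s b_1 - x^s, \qquad da_1 = z^s\, db_1.
\]
In particular $db_1 \neq 0$, and
\[
(1 : z^s : x^s) = (db_1 : da_1 : b_1\, da_1 - a_1\, db_1).
\]
By Lemma \ref{Lpl} and \eqref{Egauss}, we have $sM \leq 2h(1:a_1:b_1) \leq 4N/r$. Thus $qM \leq 4N$, contrary to \eqref{EMN}.
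\end{proof}

As a consequence, each of $x$ and $z$ has height close to $N$.

\begin{cor} \label{Clarge}
We have
\begin{equation} \label{Elarge}
q \cdot h(x) > (q-3) N, \qquad q \cdot h(z) > (q-3) N.
\end{equation}
\end{cor}
\begin{proof}
Write $a = \alpha^q$ and $b = \beta^q$. Then $\beta \neq 0$, and $h(1:\alpha:\beta) \leq 2N/q$ by \eqref{Egauss}. Equation \eqref{Eslope} gives $\alpha = \beta z - x$, so
\[
(1:x:z) = (\beta : \beta x : x + \alpha) = (1 : \beta z - \alpha : z).
\]
Bounding the poles of the entries in the last two tuples, we obtain
\[
M \leq h(x) + h(1:\alpha:\beta), \qquad M \leq h(z) + h(1:\alpha:\beta).
\]
The assertion now follows from \eqref{EMN}.
\end{proof}

\subsection{Descent II (Intercepts)}

Substitute $y = \eta + ax$ for the linear term of \eqref{Esol}, and write $z^{q+1} = z^q (\xi + bx)$. This gives
\[
y^q - \eta + z^q \xi = \psi (x)^e + (a + x^q - z^q b)\, x.
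\]
The last term vanishes by \eqref{Eslope}. Hence
\begin{equation} \label{Eint}
y^q - \eta + z^q \xi = \psi (x)^e.
\end{equation}

\begin{prop} \label{Pint}
\begin{itemize}
\item[(i)] There are $\xi_1, \eta_1 \in K$ with $\xi = \xi_1^e$ and $\eta = \eta_1^e$. They satisfy $h(1:\xi_1:\eta_1) \leq 2N/e$.
\item[(ii)] We have $d\xi_1 = 0$ and $d\eta_1 = - \psi' (x)\, dx$.
\end{itemize}
\end{prop}
\begin{proof}
We begin with (i). Suppose that $\xi$ and $\eta$ are not both $e$-th powers. Then $\xi = \xi_0^r$ and $\eta = \eta_0^r$, where $r$ is a power of $p$ with $1 \leq r < e$ and $(d\xi_0, d\eta_0) \neq (0,0)$. Taking $r$-th roots in \eqref{Eint}, we get
\[
y^{q/r} - \eta_0 + z^{q/r} \xi_0 = \psi (x)^{e/r}.
\]
Both $q/r$ and $e/r$ are divisible by $p$, so $d\eta_0 = z^{q/r}\, d\xi_0$. In particular $d\xi_0 \neq 0$. By Lemma \ref{Lpl} and \eqref{Egauss},
\[
\frac{q}{r} \cdot h(z) = h(d\xi_0 : d\eta_0) \leq 2h(1:\xi_0:\eta_0) \leq \frac{4N}{r}.
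\]
This contradicts \eqref{Elarge}. Hence $\xi_1$ and $\eta_1$ exist, and the bound on their height follows from \eqref{Egauss}.

We turn to (ii). Take $e$-th roots in \eqref{Eint} and differentiate. Since $p$ divides $q/e$, the result is
\begin{equation} \label{Elast}
z^{q/e}\, d\xi_1 = d\eta_1 + \psi' (x)\, dx.
\end{equation}
It remains to prove that $d\xi_1 = 0$. Let $E$ be the polar divisor of $(\xi_1, \eta_1)$, and let $D$ be that of $x$. Then $\deg E \leq 2N/e$ and $\deg D \leq N$. By Lemma \ref{Lpl}, the differentials $d\xi_1$ and $d\eta_1$ are global sections of $\Omega_\Gamma (2E)$, and $\psi' (x)\, dx$ is a global section of $\Omega_\Gamma ((m+1)D)$. Thus $d\xi_1$ and the right-hand side of \eqref{Elast} are both global sections of $\Omega_\Gamma (2E + (m+1)D)$. If $d\xi_1 \neq 0$, then their ratio is $z^{q/e}$, and so
\[
\frac{q}{e} \cdot h(z) \leq \frac{4N}{e} + (m+1) N.
\]
By the third condition in \eqref{Ehyp}, this implies $q \cdot h(z) \leq (q-3)N$, contrary to \eqref{Elarge}.
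\end{proof}

\subsection{Rational and elliptic curves on $X_\psi$}

\begin{thm} \label{Tcurves}
Let $\psi \in k[T]$ be a polynomial of degree $m$. Then every curve on $X_\psi$ of geometric genus at most $1$ is one of the $q+1$ lines in the plane at infinity. In particular, $X_\psi$ is not uniruled.
\end{thm}
\begin{proof}
Suppose that some curve of geometric genus at most $1$ on $X_\psi$ is not contained in the plane at infinity, and let $\Gamma$ be its normalization. The affine coordinates give a solution over the function field of $\Gamma$. Hence there is a minimal solution, possibly for another polynomial of degree $m$. We denote it by $(\psi, x, y, z)$ again.

Since $p \nmid m$, the polynomial $\psi'$ has degree $m-1$. By Proposition \ref{Pint} and Lemma \ref{Lzero},
\[
(m-1) \cdot h(x) \leq 2 h(\eta_1) \leq \frac{4N}{e}.
\]
As $(m-1)e \geq 5$, we obtain $h(x) \leq \frac{4}{5} N$. On the other hand, \eqref{Elarge} and $q \geq 16$ give $h(x) > \frac{13}{16} N$. This is a contradiction. The first assertion now follows from Proposition \ref{Psmooth}, (i).

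Finally, let $T \times \mbP^1 \dashrightarrow X_\psi$ be a dominant rational map, where $T$ is a curve. It is generically finite. So the image of $\{t\} \times \mbP^1$, for a general point $t \in T$, is a rational curve not contained in the plane at infinity. We have just shown that there is no such curve.
\end{proof}

\section{Failure of Shioda's conjecture in $\mbP^3$}

We now put the two halves together, and deduce Theorems \ref{TA} and \ref{TC}.

\subsection{The counterexamples}

\begin{thm} \label{Tmain}
Let $R \in k[T]$ be an additive polynomial of degree $m-1$, and set $\psi := T \cdot R(T)$. Then $X_\psi$ is a smooth surface in $\mbP^3$ which is simply connected and supersingular, but not uniruled.
\end{thm}
\begin{proof}
Combine Proposition \ref{Psmooth}, (i), Proposition \ref{Pss}, and Theorem \ref{Tcurves}.
\end{proof}

\begin{exa} \label{Eexp}
The following triples satisfy \eqref{Ehyp}, and they continue to do so when $q$ is replaced by a larger power of $p$:
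\[
(q, e, m) =
\begin{cases}
(32, 4, 3) & \text{if $p=2$}, \\
(27, 3, 4) & \text{if $p=3$}, \\
(p^2, p, 2) & \text{if $p \geq 5$}.
\end{cases}
\]
In each case $R(T) := T^{m-1}$ is additive, so Theorem \ref{Tmain} applies to $\psi = T^m$. The resulting surface is the one in Theorem \ref{TA}, with $n = me$.
\end{exa}

\subsection{Specialization to the Fermat surface}

\begin{cor} \label{Cpencil}
Let $\psi$ be as in Theorem \ref{Tmain}. Then $X_{t\psi}$ is smooth and supersingular for every $t \in k$. It is unirational if $t=0$, and it is not uniruled if $t \neq 0$.
\end{cor}
\begin{proof}
By Propositions \ref{Psmooth} and \ref{Pss} and Theorem \ref{Tcurves}, only the unirationality of $X_0$ remains. This is Shioda's result (cf.~\cite{Sh1}), whose proof takes the following form in our coordinates. Adjoin to $k(X_0)$ an element $\tau$ with $\tau^q = x-z$, and put $\sigma := y - \tau z$. The equation $y^q - y = x^{q+1} - z^{q+1}$ becomes
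\[
\sigma^q - \sigma - \tau^{q(q+1)} = (\tau + \tau^{q^2})\, z.
\]
Hence $z$, $x$, and $y$ all lie in $k(\sigma, \tau)$. So $k(X_0)(\tau) = k(\sigma, \tau)$ is purely transcendental over $k$.
\end{proof}

\begin{rema}[The role of $\psi$]
The term $\psi (x)^e$ is a $p$-th power, so it does not appear in the differential relation \eqref{Ediff}. That relation is therefore the same for $X_\psi$ as for the unirational surface $X_0$. The two surfaces are first distinguished in \eqref{Elast}, after $e$-th roots of the intercepts have been extracted.
\end{rema}

\end{document}
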